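\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbf R}
\newcommand{\cR}{\mathcal R}
\newcommand{\av}{\operatorname{av}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The threshold between extinction and blow-up for the critical Fujita equation with classical or fractional Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the large time behavior of all global solutions of $u_t=-(-\Delta)^{\alpha/2}u+u^{(d+\alpha)/(d-\alpha)}$, $0<\alpha\le2$, $d>\alpha$, with non-negative, bounded and integrable initial values. No symmetry is assumed. Each ray of initial values contains exactly one point which leads neither to extinction nor to finite time blow-up. The corresponding solution approaches a single rescaled steady state. It converges if $d>2\alpha$. Its maximum is asymptotic to a multiple of $\log t$ if $d=2\alpha$, and to a multiple of $t^{2-d/\alpha}$ if $d<2\alpha$. For $\alpha=2$ this proves the conjecture of Fila and King for integrable data.
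\end{abstract}

\section{Introduction}

Our subject is the Fujita equation with the Sobolev critical power,
\begin{equation}\label{IVP}
\partial_tu=\Delta_\alpha u+u^p,\qquad u(0,\cdot)=\varphi\ge0,\qquad p=\frac{d+\alpha}{d-\alpha},
\end{equation}
on $\RR^d$. Here $\Delta_\alpha=-(-\Delta)^{\alpha/2}$, $0<\alpha\le2$ and $d>\alpha$. Initial values are always bounded and integrable, and solutions are mild. A solution is global if its maximal time of existence $T$ is infinite. Otherwise its supremum diverges as $t\uparrow T$.

The power $p$ exceeds the exponent $1+\alpha/d$ of Fujita \cite{Fu} and Sugitani \cite{Su}, so small solutions die out and large ones blow up. Birkner, L\'opez-Mimbela and Wakolbinger \cite{BLW} studied an explicit family $u_{c,A}$ of steady states of \eqref{IVP}, with center $c$ and height $A$. These are the extremals of Lieb \cite{Lieb}, and we call them bubbles. By a Feynman--Kac argument it was shown in \cite{BLW} that $(1-\eps)u_{c,A}$ leads to extinction and $(1+\eps)u_{c,A}$ to blow-up. The conjecture made there that no other positive bounded steady states exist was confirmed in \cite{CLO,Li}. Thus the bubbles lie on the border between the two regimes, and one would like to know whether they govern all of that border.

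For $\alpha=2$ this question has a long history, see \cite{QS,QS2}. The results closest to ours are the following.

-- For radial data which decay fast enough, Fila and King \cite{FK} predicted by matched asymptotics that the maximum of the threshold solution behaves like $t^{1/2}$ if $d=3$, like $\log t$ if $d=4$, and like a constant if $d\ge5$.

-- Particular solutions with these growth rates were constructed by del Pino, Musso and Wei \cite{dPMW} for $d=3$, and by Wei, Zhang and Zhou \cite{WZZ} for $d=4$.

-- For $d\ge7$, the dynamics near a bubble was classified by Collot, Merle and Rapha\"el \cite{CMR}, and the radial dynamics by Kim and Merle \cite{KM}. In the same dimensions Wang and Wei \cite{WW} excluded finite time concentration of positive solutions. For the radial case of the latter question see \cite{GV,QS}.

-- Non-negative solutions which are bounded in the energy space resolve into finitely many bubbles \cite{Ar}. This leaves their number and their sizes undetermined.

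For $\alpha<2$, special concentrating solutions have been constructed in \cite{CWZ,CWWY}. Neither intersection numbers nor the Giga--Kohn monotonicity formula can be used here in general (see \cite{DSWW} for $\alpha=1$).

In this paper we treat all $\alpha\in(0,2]$ and all $d>\alpha$. For an arbitrary $\varphi\not\equiv0$ we prove (Theorem \ref{main}):

(i) There is exactly one $\kappa^*$ for which the initial value $\kappa^*\varphi$ leads neither to extinction nor to finite time blow-up.

(ii) The solution starting from $\kappa^*\varphi$ is asymptotic to one bubble $u_{c(t),A(t)}$.

(iii) If $d>2\alpha$, then $u_{c(t),A(t)}$ converges to a fixed bubble. If $d=2\alpha$, then $A(t)\sim C\log t$. If $d<2\alpha$, then $A(t)\sim Ct^{2-d/\alpha}$.

To our knowledge this classification is new also for $\alpha=2$. The part of the conjecture in \cite{FK} which concerns non-integrable data is not addressed.

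The main point of the proof is a sign. If $u^p$ is expanded around one bubble, the remainder is non-negative by convexity, whatever else the solution contains. The scaling mode of the bubble has a fixed sign outside its core. Hence the surroundings can only push a bubble to expand, and no fine description of a multi-bubble configuration is needed. As in \cite{KM}, quadratic errors are absorbed by the dissipation of energy. We bound the dissipation by a one-sided {\L}ojasiewicz inequality, of the kind used by Brendle \cite{Br} for the Yamabe flow, together with Fourier splitting \cite{Sch}. For $d\le2\alpha$ the rates come from an asymptotic conservation law: the Riesz potential of $u$ at the center of the bubble has a positive limit.

\section{The threshold theorem}

Throughout, $s=\alpha/2$, $a=(d-\alpha)/2$ and $b=(d+\alpha)/2$, so that $p=b/a$, $p-1=\alpha/a$ and $p+1=d/a$. Let $\Lambda=-\Delta_\alpha$, let $P_t=e^{-t\Lambda}$ have kernel $k_t$, and let $I=\Lambda^{-1}$ be convolution with $G=\int_0^\infty k_t\,dt=g_0|x|^{-2a}$. We write $\|w\|=\la\Lambda w,w\ra^{1/2}$ for the norm of $\dot H^s$, $\|\cdot\|_*$ for the dual norm, $\|\cdot\|_q$ for the norm of $L^q$, and $\av_B$ for the average over $B$. The energy is
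\[
E(w)=\tfrac12\|w\|^2-\tfrac1{p+1}\|w\|_{p+1}^{p+1}.
\]
The rescalings $u\mapsto r^au(t_0+r^\alpha t,x_0+rx)$ preserve \eqref{IVP}, $\|u\|$, $\|u\|_{p+1}$ and $\iint u_t^2$. Let $U=U(0)(1+|x|^2)^{-a}$ solve $\Lambda U=U^p$. The bubbles are
\[
U_\theta(x)=\lambda^{-a}U\big((x-z)/\lambda\big),\qquad\theta=(\lambda,z)\in(0,\infty)\times\RR^d .
\]
Distances between parameters refer to the hyperbolic metric $\lambda^{-2}(d\lambda^2+dz^2)$, while $|\cdot|$ is always Euclidean.

\begin{theorem}\label{main}
Let $0\le\varphi\in L^1\cap L^\infty$, $\varphi\ne0$, and let $u^\kappa$ be the solution with initial value $\kappa\varphi$. There is $\kappa^*\in(0,\infty)$ with the following properties.

a) If $0<\kappa<\kappa^*$, then $u^\kappa$ is global and $\kappa P_t\varphi\le u^\kappa(t)\le C_\kappa P_t\varphi$.

b) If $\kappa>\kappa^*$, then $u^\kappa$ blows up in finite time.

c) The solution $u=u^{\kappa^*}$ is global, and for suitable $\theta(t)=(\lambda(t),z(t))$
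\begin{equation}\label{conv}
\|u(t)-U_{\theta(t)}\|+\lambda(t)^a\|u(t)-U_{\theta(t)}\|_\infty\to0\qquad(t\to\infty).
\end{equation}
If $d>2\alpha$, then $\theta(t)$ converges in $(0,\infty)\times\RR^d$. Otherwise, for some $C\in(0,\infty)$,
\[
\|u(t)\|_\infty\sim C\log t\quad(d=2\alpha),\qquad\|u(t)\|_\infty\sim Ct^{2-d/\alpha}\quad(d<2\alpha).
\]
\end{theorem}

\subsection{Reduction to tame solutions}

By standard semigroup theory, for $0<t<T$ a solution is continuous in $H^\alpha\cap L^1\cap L^\infty$, is $C^1$ in $L^2$, and depends continuously on its initial value. Moreover
\[
\tfrac d{dt}E(u)=-\omega^2,\qquad\omega(t):=\|u_t(t)\|_2 .
\]
We call $u$ \emph{tame} if for all $0<t<T$ and all $\sigma>0$
\begin{equation}\label{tame}
E(u(t))\ge0,\qquad P_\sigma u(t)\le((p-1)\sigma)^{-a/\alpha}.
\end{equation}
Global solutions are tame, by two classical arguments \cite{Le,We}. First, $y=\|u\|_2^2$ satisfies $y'\ge-2(p+1)E$ and $-yE'\ge y'^2/4$. Once $E<0$, the quotient $-E/y^{(p+1)/2}$ increases and $y$ explodes. Second, $y(\tau)=P_{\sigma-\tau}u(t+\tau)(x)$ is finite on $[0,\sigma]$, and $y'\ge y^p$ by Jensen's inequality.

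\begin{theorem}\label{dich}
A non-zero tame solution is global. Either $u(t)\le CP_tu(0)$ for all $t$, or $u$ behaves as in Theorem \ref{main} c).
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} from Theorem \ref{dich}]
Consider the set of $\kappa>0$ for which $u^\kappa$ is global and bounded by a multiple of $P_t\varphi$. It is an interval by comparison, and it is bounded by \eqref{tame}. If $(p-1)\int_0^\infty\|P_\sigma\psi\|_\infty^{p-1}d\sigma<1$, then
\[
\Big(1-(p-1)\int_0^t\|P_\sigma\psi\|_\infty^{p-1}d\sigma\Big)^{-1/(p-1)}P_t\psi
\]
is a supersolution. This condition is open in $L^1\cap L^\infty$. It holds for small multiples of $\varphi$, and for $\psi=u^\kappa(t_0)$ if $\kappa$ is in our set and $t_0$ is large. So the set is an open interval $(0,\kappa^*)$.

The solution $u^{\kappa^*}$ is tame by continuous dependence, and Theorem \ref{dich} gives c). If $\kappa>\kappa^*$, then $u^\kappa\ge(\kappa/\kappa^*)u^{\kappa^*}$ as in \cite{BLW}, the right side being a subsolution. Were $u^\kappa$ global, we would get $\liminf\|u^\kappa(t)\|_{p+1}>\|U\|_{p+1}$, which Theorem \ref{dich} forbids.
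\end{proof}

\subsection{Known facts}

(F1) One has $|\nabla^jk_t(x)|\lesssim t(t^{1/\alpha}+|x|)^{-d-\alpha-j}$, and $k_t(x)\gtrsim t^{-d/\alpha}$ for $|x|\lesssim t^{1/\alpha}$. If $\alpha<2$, the bound with $j=0$ is two-sided. Consequently
\begin{equation}\label{decay}
P_\sigma(1+|\cdot|)^{-\gamma}\lesssim(1+\sigma^{1/\alpha}+|\cdot|)^{-\gamma}\qquad(0<\gamma<d),
\end{equation}
and Duhamel's formula gives, for $0\le t-t'\lesssim r^\alpha$,
\begin{equation}\label{back}
\int_{B_r}u(t')+\int_{t'}^t\!\int_{B_r}u^p\lesssim\int_{B_r}u(t).
\end{equation}

(F2) A non-negative $w\in\dot H^s$ with $\Lambda w=w^p$ is $0$ or a bubble \cite{CLO,Li}.

(F3) Let $V_\theta=pU_\theta^{p-1}$. The form $\|\psi\|^2-\int V_\theta\psi^2$ on $\dot H^s$ has Morse index one, and its kernel is spanned by the $d+1$ derivatives $\partial_\theta U_\theta$. Every bounded solution of $\psi=I(V_\theta\psi)$ lies in this kernel \cite{CFW,DdPS}.

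(F4) A bounded sequence in $\dot H^s$ has a subsequence with a profile decomposition \cite{Ge}. The profiles are weak limits of rescalings whose parameters have diverging mutual distances. The quantities $\|\cdot\|^2$ and $\|\cdot\|_{p+1}^{p+1}$ decouple. The remainder after $J$ profiles has an $L^{p+1}$ norm whose upper limit tends to $0$ as $J\to\infty$.

(F5) For $0<\gamma<(p+1)/2$ one has $\int U_\theta^{p+1-\gamma}U_{\theta'}^\gamma\asymp(\int U_\theta^pU_{\theta'})^\gamma$; compare \cite{FG}. By M\"obius invariance it suffices to check this for concentric bubbles, where it is elementary.

\medskip
Finally, put $\mu=\int U_\theta^p$, which is a constant multiple of $\lambda^a$, and $G_\theta=g_0(\lambda^2+|x-z|^2)^{-a}$. Then $U_\theta=\mu G_\theta$. We normalize the scaling mode as
\begin{equation}\label{Z}
Z_\theta=\partial_\mu U_\theta=\frac{|x-z|^2-\lambda^2}{|x-z|^2+\lambda^2}\,G_\theta,\qquad W_\theta=\Lambda Z_\theta=V_\theta Z_\theta=\partial_\mu U_\theta^p .
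\end{equation}
Thus $\int W_\theta=1$ and $\la U_\theta^p,Z_\theta\ra=0$. With $\rho=\lambda+|x-z|$,
\begin{equation}\label{dZ}
|\nabla^jZ_\theta|\lesssim\rho^{-2a-j},\qquad|\partial_\lambda Z_\theta|\lesssim\lambda\rho^{-2a-2}.
\end{equation}

\section{Resolution into bubbles}

\begin{lemma}\label{reg}
Let $u\ge0$ be a solution for $-2^\alpha\le t\le0$, and put $\mathcal Q_r=[-r^\alpha,0]\times B_r$.

a) If $u\le K$ on $\mathcal Q_2$ and $\av_{B_r}u(0)\le mr^s$ for all $r\ge1$, then $\|u(t)\|_{C^\gamma(B_1)}\le C_{K,\gamma}m$ for $-1\le t\le0$ and $\gamma<\alpha$.

b) For every $\eps>0$ there is $\delta>0$ such that $u\le\eps$ on $\mathcal Q_1$ whenever $u$ is tame and $\sup_t\|u(t)\|_{L^{p+1}(B_2)}\le\delta$.
\end{lemma}

\begin{proof}
a) By \eqref{back}, the averages of $u(t)$ and of $\int u^pdt$ over $B_r$ are $O(mr^s)$. Since $s<\alpha$, (F1) shows that in Duhamel's formula the initial value and the sources outside a cylinder contribute $O(m)$, together with all $x$-derivatives, in any smaller cylinder. Inside $\mathcal Q_2$ we have $u^p\le K^{p-1}u$. Finitely many applications of Young's inequality on shrinking cylinders lead from $L^1$ to $L^\infty$, and then to $C^\gamma$.

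b) Suppose the claim fails for a sequence $\delta\to0$. Maximize $\rho^au$ over $\mathcal Q_2$, where $\rho=\min\{2-|x|,(t+2^\alpha)^{1/\alpha}\}$. Rescale around the maximum point, taking for $r$ a small fixed multiple of the value of $u^{-1/a}$ there. We obtain tame solutions which are uniformly bounded on $\mathcal Q_2$ and have a fixed positive value at the origin. By \eqref{tame} and a) they are equicontinuous at time $0$. This contradicts $\delta\to0$.
\end{proof}

From now on $u$ is a fixed non-zero tame solution, and constants may depend on it. After a shift of time, $u(0)\in H^\alpha$ and $\int_0^T\omega^2\le E(u(0))$.

\begin{lemma}\label{bound}
$\sup_{t<T}\|u(t)\|<\infty$.
\end{lemma}

\begin{proof}
Fix $t$, and write $u=u(t)$ and $X=\int u^{p+1}$. For a large $K$ put
\[
\sigma(x)=\min\{t,Ku(x)^{1-p}\},\qquad f_\sigma=u^p1_{\{\sigma<\sigma(\cdot)\}},\qquad g=\int_0^tP_\sigma f_\sigma\,d\sigma .
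\]
We have $\|P_tu\|\le\|u(0)\|+t^{-1/2}\|u(t)-u(0)\|_2\le C$. Together with \eqref{tame} this gives
\begin{equation}\label{b1}
\la g,\Lambda u\ra=\int u^p(x)\big(u-P_{\sigma(x)}u\big)(x)\,dx\ge(1-CK^{-a/\alpha})X-CX^{p/(p+1)} .
\end{equation}
Since $P_\sigma G$ decreases in $\sigma$,
\begin{align*}
\|g\|^2&=\iint u^p(x)u^p(y)\big(G-P_{\sigma(x)}G-P_{\sigma(y)}G+P_{\sigma(x)+\sigma(y)}G\big)(x-y)\\
&\le\iint u^p(x)u^p(y)\big(G-P_{\sigma(x)\wedge\sigma(y)}G\big)(x-y)=\int_0^t\la f_\sigma,P_\sigma f_\sigma\ra\,d\sigma .
\end{align*}
By convexity, $f_\sigma\le u(t-\sigma)^p+pK\sigma^{-1}|u(t)-u(t-\sigma)|$. We insert this in the second factor and use three bounds: $\int_0^tP_\sigma u(t-\sigma)^pd\sigma\le u$, $\int\|f_\sigma\|_2^2d\sigma\le KX$, and Hardy's inequality $\int\sigma^{-2}\|u(t)-u(t-\sigma)\|_2^2d\sigma\le4\int\omega^2$. The result is $\|g\|^2\le X+C_K\sqrt X$. Therefore
\[
\la g,\Lambda u\ra\le\tfrac12\|g\|^2+\tfrac12\|u\|^2\le\big(\tfrac12+\tfrac1{p+1}\big)X+C_K\sqrt X+E(u(0)).
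\]
For large $K$, comparison with \eqref{b1} bounds $X$, and hence $\|u\|$.
\end{proof}

We say that $w\ge0$ with $\|w\|\le C$ is \emph{$\delta$-close to $N$ bubbles} if $\|w-\sum_1^NU_{\theta_i}\|_{p+1}\le\delta$ for parameters with mutual distances at least $1/\delta$. To select the parameters, consider $H_w(\theta)=\la w,U_\theta^p\ra$. Its hyperbolic derivatives are $O(\|w\|_{p+1})$. For $w=U_{\theta'}$ it equals $\|U\|^2-\frac12\|U_\theta-U_{\theta'}\|^2$. This function has a unique and non-degenerate global maximum, and it vanishes at infinity together with its derivatives.

So for small $\delta$ the function $H_w$ has exactly $N$ critical points with value near $\|U\|^2$. They are uniformly non-degenerate and close to the $\theta_i$. We always take these points as the parameters. At each of them
\begin{equation}\label{orth}
\la w,\partial_\theta U_\theta^p\ra=\la w-U_\theta,\partial_\theta U_\theta^p\ra=0 .
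\end{equation}
If $w$ is a $C^1$ function of time in $L^2$, the implicit function theorem gives $C^1$ curves $\theta_i(t)$. Since $\|\lambda\partial_\theta U_\theta^p\|_2\lesssim\lambda^{-s}$, they satisfy
\begin{equation}\label{speed}
|\dot\theta|\lesssim\lambda^{1-s}\|w_t\|_2,\qquad\big|\tfrac d{dt}\lambda^s\big|+\big|\tfrac d{dt}(\lambda+|z|)^s\big|\lesssim\|w_t\|_2 .
\end{equation}

\begin{proposition}\label{res}
Let $u^*=0$ if $T=\infty$, and let $u^*\in\dot H^s$ be the $L^2$ limit of $u(t)$ as $t\uparrow T$ otherwise. There are $N\ge0$ and, for $t$ near $T$, curves $\theta_1,\dots,\theta_N$ with diverging mutual distances such that
\[
\Big\|u(t)-u^*-\sum U_{\theta_i(t)}\Big\|_{p+1}\to0\qquad(t\uparrow T).
\]
They satisfy \eqref{orth} and \eqref{speed} with $w=u$. If $T<\infty$, then $N\ge1$, $\lambda_i\to0$, and the $z_i$ converge.
\end{proposition}

\begin{proof}
Let $t_n\uparrow T$ and apply (F4) to $u(t_n)-u^*$. If $T<\infty$, this sequence tends to $0$ in $L^2$, so the scales of all non-zero profiles tend to $0$. Rescale $u$ around $t_n$ by the parameters of one profile. Use the rescaled time interval $[0,1]$ if $T=\infty$, and $[-1,0]$ if $T<\infty$. On this interval $\iint u_t^2\to0$. By Lemma \ref{bound} and Rellich's theorem the rescaled solutions converge to the profile in $L^p_{\rm loc}$ at every time. So the profile is a non-negative steady state.

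By (F2) the non-zero profiles are bubbles, and their number $N$ is finite. Thus $\int u(t_n)^{p+1}\to\int(u^*)^{p+1}+N\int U^{p+1}$. As $\int u(t)^{p+1}$ is continuous in $t$, the number $N$ does not depend on the sequence.

The parameters are selected as above. The term $H_{u^*}$ does not interfere, because it tends to $0$ with its derivatives as $\lambda\to0$. If $T<\infty$, the $z_i$ converge by \eqref{speed}. In that case $N=0$ is impossible, since Lemma \ref{reg} b) on small balls would show that $u$ is bounded.
\end{proof}

\section{Some preparatory lemmas}

Let $0\le w\in L^{p+1}\cap L^\infty$, and let $\theta$ satisfy \eqref{orth}. We set
\[
\psi=w-U_\theta,\qquad R=w^p-U_\theta^p-V_\theta\psi,\qquad\cR=\int R\,G_\theta,\qquad\beta=Iw^p-w .
\]
The function $\psi$ contains all the other bubbles and need not be small. By convexity $0\le R\le w^p+(p-1)U_\theta^p$. Hence Rellich's theorem and H\"older's inequality show that
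\begin{equation}\label{Rsmall}
\lambda^a\cR\to0\quad\text{if }\lambda^aw(z+\lambda\,\cdot)\rightharpoonup U\text{ in }\dot H^s .
\end{equation}

\begin{lemma}\label{one}
Let $p+1\le q<\infty$, and let all balls be centered at $z$.

a) For $r\ge\lambda$ one has $\av_{B_r}|\psi|\lesssim r^{-d/q}\|\beta\|_q+\cR$.

b) Given $K\ge1$ and $\eps>0$ there are $\delta,C>0$ such that $\|\psi\|_{L^{p+1}(B_{2K\lambda})}\le\delta$ implies
\[
\int_{B_{K\lambda}}RG_\theta\le\eps\int_{B_{2K\lambda}}RG_\theta+C\lambda^a\big(\lambda^{-d/q}\|\beta\|_q+\cR\big)^2 .
\]

c) If $\|\psi\|_{p+1}$ is small enough, then $\|\psi\|_q\lesssim\|\beta\|_q$.
\end{lemma}

\begin{proof}
By scaling we take $\theta=(1,0)$ and write $V=V_\theta$. Let $\mathcal X\supset L^q$ be the space with norm $\sup_{r\ge1}\av_{B_r}|\cdot|$. We have $\av_{B_r}G(\cdot-y)\lesssim(r+|y|)^{-2a}$ and $V\lesssim(1+|y|)^{-2\alpha}$. So on $\mathcal X$ the operator $IV$ is the norm limit of the compact operators $IV1_{B_\rho}$. The same holds on $L^q$ by the Hardy--Littlewood--Sobolev (HLS) inequality, since $V\in L^{d/\alpha}$. A fixed point of $IV$ in $\mathcal X$ is bounded, by local regularity on the balls of radius $(1+|x|)/2$ around $x$. By (F3) it is a combination of the derivatives $Z^j$ of $U_\theta$.

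Let $\Pi=\sum_j\la\cdot,VZ^j\ra Z^j$. The range of $1-IV$ is orthogonal to the $VZ^j$, so $1-IV+\Pi$ is injective. By the Fredholm alternative its inverse $S$ is bounded on $\mathcal X$ and on $L^q$. Since $\Pi\psi=0$ by \eqref{orth},
\[
\psi=I(V\psi+R)-\beta,\qquad\psi=S(IR)-S\beta .
\]
Now a) follows from $\|IR\|_{\mathcal X}\lesssim\cR$. Part c) follows from $R\le\eps V|\psi|+C_\eps|\psi|^p$ and HLS, which make $\|IR\|_q$ a small multiple of $\|\psi\|_q$.

For b) we may assume that $\eta:=\|\beta\|_q+\cR\le1$. On $B_{2K}$ we have $G_\theta\asymp1$ and $R\asymp\Gamma(|\psi|)$, where $\Gamma(y)=y^2(1+y)^{p-2}$. Split $|\psi|1_{B_{2K}}=\psi_1+\psi_2$ according to whether $|\psi|\le1$ or not. Then
\[
\|\psi_1\|_2^2+\|\psi_2\|_p^p\lesssim\cR':=\int_{B_{2K}}R .
\]
For $\rho\le1$ let $G^\rho=G1_{B_\rho}$. By a), on $B_K$
\[
|\psi|\lesssim|\beta|+C_\rho\eta+y_1+y_2,\qquad y_1=G^\rho*\psi_1,\quad y_2=G^\rho*\psi_2^p .
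\]
The function $y_1$ is bounded, so $\int\Gamma(y_1)\lesssim\rho^{2\alpha}\cR'$. Next, $\Gamma(y_2)\lesssim y_2+y_2^p$. Here $\|y_2\|_1\lesssim\rho^\alpha\cR'$, and $\|y_2\|_p\lesssim\delta^{p-1}\|\psi_2\|_p$ by HLS. Finally $\int_{B_K}\Gamma(|\beta|+C_\rho\eta)\le C'_\rho\eta^2$. Altogether
\[
\int_{B_K}R\lesssim(\rho^\alpha+\delta^{p(p-1)})\cR'+C'_\rho\eta^2 ,
\]
and we take $\rho$ and $\delta$ small.
\end{proof}

The next two lemmas concern a function $w(t)$, $t_0\le t<t_1$, with $\frac12\le t_1-t_0\le4$ and with the regularity of a solution. We put $f=w^p-\Lambda w$ and $h=w_t-f$, and we assume the following.
\begin{itemize}
\item[(W)] Each $w(t)$ is $\delta$-close to $N\ge1$ bubbles with $\lambda_i+|z_i|\le\delta$. For some $m\le1$ one has $\|w\|_1+\|h\|_1+\|h\|_\infty\lesssim m$. Moreover $\liminf_{t\uparrow t_1}E(w)\ge NE(U)$.
\end{itemize}
Here $\delta$ is small, and $o(1)$ refers to $\delta\to0$. An index $i$ refers to $\theta_i$. We write
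\[
\Sigma=\sum U_i,\qquad\phi=w-\Sigma,\qquad\Omega=\|f\|_2+m .
\]

\begin{lemma}\label{diss}
Under (W),
\begin{gather}
\mu_i\lesssim m^{1/p}\|\phi\|_{p+1}^{1-1/p},\qquad\int_{\{w>2\Sigma\}}w^p\lesssim\|w\|_1^{1/p}\|\phi\|_{p+1}^{p-1/p},\label{mass}\\
\|\phi\|+\|f\|_*+\|w\|_p^p+\mu_i\lesssim\Omega,\label{static}\\
E(w(t))-NE(U)\le Cm^2,\qquad\int_t^{t_1}\Omega^2\le Cm^2\qquad(t\ge t_0+\tfrac14).\label{dyn}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1.} For $r\ge\lambda_i$, integrating $U_i\le w+|\phi|$ over $B_r(z_i)$ gives $\mu_i\le Cmr^{-\alpha}+C\|\phi\|_{p+1}r^a$. Choose $r$ so that the last term equals $\mu_i/2$. Then $r\ge\lambda_i$ because $\delta$ is small, and the first bound in \eqref{mass} follows. The second is H\"older's inequality, since $w\le2\phi$ on that set. Consequently
\begin{equation}\label{wp}
\|w\|_p^p\lesssim m^{1/p}\|\phi\|^{1-1/p}.
\end{equation}

\emph{Step 2.} Let $Q=\sum_{i\ne j}\int U_i^pU_j=o(1)$. At a point where $U_i$ is the largest of the bubbles,
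\begin{gather*}
0\le\Sigma^p-\sum U_k^p\lesssim\sum_{j\ne i}U_i^{p-\gamma}U_j^\gamma,\\
\Sigma^{p+1}\ge\sum U_k^{p+1}+(p+1)\sum_{k\ne l}U_k^pU_l-C\sum_{j\ne i}U_i^{p+1-\gamma'}U_j^{\gamma'},
\end{gather*}
for $\frac12<\gamma<\min(1,\frac p2)$ and $1<\gamma'<\frac{p+1}2$. By (F5), $\|\Sigma^p-\sum U_k^p\|_*=o(\sqrt Q)$ and $E(\Sigma)\le NE(U)-Q/2+o(Q)$. The convexity of $y^{p+1}$ then gives
\[
E(w)\le NE(U)-Q/3+\|\phi\|^2 .
\]

For small $\delta$, every $\xi\in\dot H^s$ satisfies
\[
\|\xi\|\lesssim\|\Lambda\xi-p\Sigma^{p-1}\xi\|_*+\sum_i|\la\xi,\lambda_i\partial_\theta U_i^p\ra| .
\]
Otherwise there is a sequence with $\delta\to0$, $\|\xi\|=1$ and right side tending to $0$. By (F3) its weak limit in the frame of each bubble is $0$. Then $\int\Sigma^{p-1}\xi^2\lesssim\sum\int U_i^{p-1}\xi^2\to0$, so $\|\xi\|\to0$, which is absurd.

We apply this to $\phi$. The pairings are $O(Q)$ by \eqref{orth}, and $\Lambda\phi=w^p-\sum U_k^p-f$. This yields $\|\phi\|\lesssim\|f\|_*+o(\sqrt Q)+o(\|\phi\|)$. We conclude that
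\begin{equation}\label{loj}
E(w)-NE(U)+Q/4+\|\phi\|^2\le C\|f\|_*^2 .
\end{equation}

\emph{Step 3.} We have $\frac d{dt}E(w)=-\|f\|_2^2-\la f,h\ra$. So $e=E(w)-NE(U)+Cm^2(t_1-t)$ satisfies $e'\le-\frac12\|f\|_2^2$, and $e\ge0$ by (W). Hence \eqref{loj} gives $e+\|\phi\|^2\lesssim\|f\|_*^2+m^2$.

Since $|\hat f(\xi)|\le\|w\|_p^p+Cm|\xi|^\alpha$, splitting the frequencies at $|\xi|^\alpha=1/\tau$ gives
\[
\|f\|_*\le\tau^{1/2}\|f\|_2+C\tau^{-C}(m+\|w\|_p^p),\qquad0<\tau\le1 .
\]
By \eqref{wp} and Young's inequality, $\|f\|_*\lesssim\tau^{1/2}\|f\|_2+\tau^{-C'}m$. With $\tau=1$ we obtain \eqref{static}.

Furthermore $y=e/m^2$ satisfies $y\lesssim-\tau y'+\tau^{-2C'}$ for all $\tau\le1$. Thus $y'\le-cy^{1+c}$ whenever $y$ is large. This bounds $y$ for $t\ge t_0+\frac14$, whatever its initial value, and \eqref{dyn} follows.
\end{proof}

For $d\le2\alpha$ we now introduce the almost monotone quantity. Since $4a+2>d$, the integral $\la U_\theta,\partial_\lambda Z_\theta\ra$ converges. By scaling it is the derivative of a multiple $J(\lambda)$ of $\lambda^{\alpha-a}$. We define
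\[
\Phi_i=\la w,Z_i\ra-J(\lambda_i),\qquad\Phi=\sum\Phi_i .
\]

\begin{lemma}\label{mono}
Let $d\le2\alpha$. Under (W),
\begin{gather}
\Phi_i=(1+o(1))\int wG_i,\label{Phi}\\
\cR_i\gtrsim\mu_j(\lambda_i+\lambda_j+|z_i-z_j|)^{-2a}\qquad(j\ne i),\label{inter}\\
\Phi'\ge\sum\la h,Z_i\ra+\tfrac14\sum\cR_i-C\Omega^2 .\label{star}
\end{gather}
If $N=1$ and $h=0$, then $|\Phi'|\lesssim\Omega^2$.
\end{lemma}

\begin{proof}
By \eqref{Z} and H\"older's inequality, $|\Phi_i-\int wG_i|\lesssim\lambda_i^{\alpha-a}$. On the other hand $\lambda_i^{a-\alpha}\int wG_i\to\infty$ by Fatou's lemma, because $U\notin L^2$. This proves \eqref{Phi}. In the frame of bubble $j$, the function $R_i$ tends to $U^p$ locally in measure. This proves \eqref{inter}.

Take $q=4(p+1)$, so that $d/q=a/4$. As $\alpha\ge d/2$, Sobolev's inequality and \eqref{static} give
\[
\|\beta\|_q=\|If\|_q\lesssim\|f\|_*+\|f\|_2\lesssim\Omega .
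\]
By \eqref{orth} we have $\la f,Z_i\ra=\la R_i,Z_i\ra$, and therefore
\[
\Phi_i'=\la h+R_i,Z_i\ra+\dot\lambda_i\la\psi_i,\partial_\lambda Z_i\ra+\dot z_i\cdot\la w,\partial_zZ_i\ra .
\]
In the last integral we may replace $w$ by $\psi_i$ on $B_1(z_i)$, by parity. By \eqref{dZ} and \eqref{speed}, the last two terms are bounded by
\[
C\Omega\Big(m+\mu_i+\sum_r\lambda_i^{1-s}r^{\alpha-1}\av_{B_r(z_i)}|\psi_i|\Big),
\]
where $r$ runs over the dyadic numbers in $[\lambda_i,1]$. Here $\lambda_i^{1-s}r^{\alpha-1}\le r^s$. The average is $O(r^{-a})$ by H\"older's inequality. Combining this with Lemma \ref{one} a), it is $O(r^{-a/4}\Omega+r^{-a/2}\cR_i^{1/2})$. Since $a\le s$, the sum converges, and
\begin{equation}\label{dPhi}
|\Phi_i'-\la h+R_i,Z_i\ra|\lesssim\Omega^2+\Omega\cR_i^{1/2}.
\end{equation}

By \eqref{Z}, $\la R_i,Z_i\ra\ge\frac12\cR_i-\frac32\int_{B_{2\lambda_i}(z_i)}R_iG_i$. We use Lemma \ref{one} b) with $K=2$ and $\eps=1/20$. If its hypothesis holds, the last integral is at most $(\frac1{20}+o(1))\cR_i+C\Omega^2$, in view of \eqref{Rsmall}. If its hypothesis fails, some other bubble has $\lambda_j+|z_j-z_i|\lesssim\lambda_i$. Then $\cR_j\gtrsim\lambda_i^{-a}$ by \eqref{inter}, so $\cR_i=o(\cR_j)$ by \eqref{Rsmall}. Summing over $i$ we obtain \eqref{star}.

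Finally let $N=1$. Since $p\ge3$, we have $R\lesssim U_\theta^{p-2}\psi^2+|\psi|^p$. H\"older's inequality, with the second term split at $|x-z|=1$, gives
\[
\cR\lesssim\lambda^{a/2}\|\psi\|_q^2+\|\psi\|_{p+1}^{p-2}\big(\|\psi\|_q^2+\|\psi\|_{p+1}^2\big).
\]
This is $O(\Omega^2)$ by Lemma \ref{one} c) and \eqref{static}. Now use \eqref{dPhi}.
\end{proof}

\section{Tame solutions are global}

\subsection{The case $d>2\alpha$}

\begin{proposition}\label{high}
If $d>2\alpha$, the scales $\lambda_i(t)$ are bounded away from $0$. In particular $T=\infty$.
\end{proposition}

\begin{proof}
Suppose not. Consider the first time at which $\min_j\lambda_j=2^{-n}$, and a bubble which attains this value. Follow it back to the last time at which its scale was $2^{1-n}$. Both times tend to $T$.

After rescaling we have a solution on an interval $[0,\tau]$ and a curve $\theta(t)$ with $1\le\lambda\le2$, $\lambda(0)=2$ and $\lambda(\tau)=1$. In this proof $o(1)$ refers to $n\to\infty$. We have $\int_0^\tau\omega^2=o(1)$ and $|\dot\theta|\lesssim\omega$. Hence $\tau\to\infty$ and
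\begin{equation}\label{slow}
|\theta(\sigma)-\theta(t)|\le o(1)(1+|\sigma-t|^{1/\alpha}).
\end{equation}
All other bubbles have scale at least $1$. So $\psi(t,z(t)+\cdot)\to0$ in $L^{p+1}_{\rm loc}$ and $\cR=o(1)$, uniformly in $t$. We use Lemma \ref{one} with $q=2d/(d-2\alpha)$, for which $\|\beta\|_q=\|Iu_t\|_q\lesssim\omega$.

Write $U_t,Z_t,W_t$ for $U_{\theta(t)},Z_{\theta(t)},W_{\theta(t)}$, and put
\begin{equation}\label{zeta}
\zeta(t)=\int_t^\tau P_{\sigma-t}W_\sigma\,d\sigma=Z_t-P_{\tau-t}Z_\tau+\int_t^\tau P_{\sigma-t}\dot Z_\sigma\,d\sigma .
\end{equation}
Since $\la u(\sigma),W_\sigma\ra=0$ for all $\sigma$, Duhamel's formula gives
\begin{equation}\label{id}
0=\la u(0),\zeta(0)\ra+\int_0^\tau\la R+V_\theta\psi+U_t^p,\zeta\ra\,dt .
\end{equation}
We estimate the four terms in turn.

\emph{Step 1: the sign of $\zeta$.} There is $K_0$ such that for $1\le\lambda\le2$
\[
P_\sigma W_{(\lambda,0)}(y)\ge\tfrac14k_\sigma(y)\qquad\text{if }\sigma^{1/\alpha}+|y|\ge K_0 .
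\]
To see this, recall that $W=W_{(\lambda,0)}$ has integral $1$ and has the sign of $|x|-\lambda$. For $\alpha<2$ the claim follows because $k_\sigma(y-x)/k_\sigma(y)\to1$ locally uniformly in $x$, by (F1). For $\alpha=2$, the mean of this quotient over $|x|=\rho$ is $e^{-\rho^2/4\sigma}$ times an increasing function of $\rho$ which is at least $1$. This settles large $\sigma$. For bounded $\sigma$ the positive tail $|y|^{-d-2}$ of $W$ dominates the Gaussian.

Let $K=2K_0+1$, $y=x-z(t)$ and $r(t)=(\tau-t)^{1/\alpha}$. By \eqref{slow} and (F1),
\[
|\zeta|\le C,\qquad\zeta\ge0\ \text{ for }|y|\ge K,\qquad\zeta\ge cG_\theta\ \text{ for }K\le|y|\le r(t).
\]
Also $\zeta(0)-Z_0\to0$ uniformly, by dominated convergence. Since $U\in L^2$, Fatou's lemma yields
\begin{equation}\label{t1}
\la u(0),\zeta(0)\ra\ge\la U_0,Z_0\ra-o(1).
\end{equation}

\emph{Step 2: the term $R$.} Split $\cR=\cR_{\rm in}+\cR_{\rm out}$ at $|y|=r(t)$. By H\"older's inequality $\cR_{\rm out}\lesssim(1+r)^{-a}$. Since also $\cR_{\rm out}=o(1)$ and $2a>\alpha$, we get $\int_0^\tau\cR_{\rm out}^2=o(1)$. For $r\ge4K$, Step 1 and Lemma \ref{one} b) give $\la R,\zeta\ra\ge c\cR_{\rm in}-C(\omega^2+\cR_{\rm out}^2)$. The remaining times form an interval of bounded length, on which $\la R,\zeta\ra\ge-C\cR=-o(1)$. Thus
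\begin{equation}\label{t2}
\int_0^\tau\la R,\zeta\ra\ge c\int_0^\tau\cR_{\rm in}-o(1).
\end{equation}

\emph{Step 3: the term $V_\theta\psi$.} Since $d>2\alpha$, Lemma \ref{one} a) and a dyadic summation give
\[
\int V_\theta|\psi|(\rho+|y|)^{-2a-\gamma}\lesssim(\omega+\cR)\rho^{-\alpha-\gamma}\qquad(\rho\ge1,\ \gamma\ge0).
\]
We have $\la V_\theta\psi,Z_t\ra=0$. To the other two terms in \eqref{zeta} we apply \eqref{decay}, \eqref{dZ} and \eqref{slow}, and then the last estimate with $\gamma=0$ and $\gamma=s$. We find
\[
|\la V_\theta\psi,\zeta\ra|\lesssim(\omega+\cR_{\rm out}+\cR_{\rm in})\Big[\frac1{1+\tau-t}+\int_t^\tau\frac{\omega(\sigma)\,d\sigma}{(1+\sigma-t)^{3/2}}\Big].
\]
The bracket is bounded in $L^2(dt)$, and it is at most $(1+\tau-t)^{-1}+o(1)$. As $\cR_{\rm in}=o(1)$,
\begin{equation}\label{t3}
\int_0^\tau|\la V_\theta\psi,\zeta\ra|\le o(1)\Big(1+\int_0^\tau\cR_{\rm in}\Big).
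\end{equation}

\emph{Step 4: the term $U_t^p$.} Let $Y_\sigma=\int_0^\sigma P_{\sigma-t}U_t^p\,dt$. By \eqref{zeta},
\[
\int_0^\tau\la U_t^p,\zeta\ra=-\la Y_\tau,Z_\tau\ra+\int_0^\tau\la Y_\sigma,\dot Z_\sigma\ra\,d\sigma .
\]
Dominated convergence gives $\la Y_\tau,Z_\tau\ra=\la U_\tau,Z_\tau\ra+o(1)$, because $\|P_\sigma Z_\tau\|_\infty\lesssim(1+\sigma)^{-2a/\alpha}$. Next,
\[
Y_\sigma-U_\sigma=\int_0^\sigma P_{\sigma-t}(U_t^p-U_\sigma^p)\,dt-\int_\sigma^\infty P_tU_\sigma^p\,dt .
\]
Fix $\gamma\in(2,d/\alpha)$. Since $2a+2\ge d$, the functions $P_t\partial_\lambda Z_\sigma$ and $P_t\nabla^2Z_\sigma$ are uniformly $O((1+t)^{-\gamma})$. Moreover $P_t\partial_zZ_\sigma$ is orthogonal to all functions which are radial about $z(\sigma)$. Therefore
\[
|\la U_t^p-U_\sigma^p,P_{\sigma-t}\partial_\theta Z_\sigma\ra|\lesssim|\theta(t)-\theta(\sigma)|(1+\sigma-t)^{-\gamma},
\]
and
\[
|\la Y_\sigma-U_\sigma,\dot Z_\sigma\ra|\lesssim\omega(\sigma)\Big[(1+\sigma)^{1-\gamma}+\int_0^\sigma\omega(t)(1+\sigma-t)^{1-\gamma}dt\Big].
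\]
The integral of the right side is $o(1)$, since $\gamma>2$. Finally $\la U_\sigma,\dot Z_\sigma\ra=\frac d{d\sigma}\la U_\sigma,Z_\sigma\ra-\dot\mu\|Z_\sigma\|_2^2$. Hence
\begin{equation}\label{t4}
\int_0^\tau\la U_t^p,\zeta\ra=-\la U_0,Z_0\ra+\int_{\mu(\tau)}^{\mu(0)}\|Z_\theta\|_2^2\,d\mu+o(1).
\end{equation}
The last integral is a positive number independent of $n$. So \eqref{t1}--\eqref{t4} contradict \eqref{id}.
\end{proof}

\subsection{The case $d\le2\alpha$}

Put $\nu=2a/\alpha\in(0,1]$. Then $k_\sigma(0)=k_1(0)\sigma^{-1-\nu}$ and $P_\sigma G(0)=c_0\sigma^{-\nu}$, where $c_0=k_1(0)/\nu$.

\begin{proposition}\label{low}
If $d\le2\alpha$, then $T=\infty$.
\end{proposition}

\begin{proof}
Suppose $T<\infty$. We may assume that exactly $N'\ge1$ of the centers $z_i$ tend to $0$.

\emph{Step 1: localization.} Since $u^*\ge P_Tu(0)$, the function $r^{-s}\av_{B_r}u^*$ tends to $\infty$ as $r\to0$. It tends to $0$ as $r\to\infty$. Choose $r_n\to0$ such that its maximum over $[r_n,\infty)$ is attained at $r_n$. Put
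\[
u_n(t,x)=r_n^au(T+r_n^\alpha t,r_nx)\quad(t\le0),\qquad m=m_n=\av_{B_1}u_n(0),
\]
where $u(T)=u^*$. Then $m\to0$, because $u^*\in L^{p+1}$. By \eqref{back}, for $t$ in a bounded interval,
\begin{equation}\label{tails}
\av_{B_r}u_n(t)+\int_t^0\av_{B_r}u_n^p\lesssim mr^s\qquad(r\ge1).
\end{equation}
By \eqref{speed}, the $N'$ rescaled bubbles have $\lambda_i+|z_i|\to0$, uniformly for such $t$. So Proposition \ref{res} and Lemma \ref{reg} show that $u_n(t)=O(m)$ in $C^\gamma_{\rm loc}(\RR^d\setminus\{0\})$ for every $\gamma<\alpha$.

Let $\chi\in C_c^\infty(B_3)$, $0\le\chi\le1$, equal $1$ on $B_2$, and let $w=\chi u_n$. Then
\[
h=[\Lambda,\chi]u_n+(\chi-\chi^p)u_n^p,\qquad|h|\lesssim m(1+|x|)^{-d-\alpha}.
\]
By Proposition \ref{res}, $\liminf_{t\uparrow0}E(w(t))\ge N'E(U)+E(w(0))$. Since $\|w(0)\|_{p+1}\to0$, we have $E(w(0))\ge\frac14\|w(0)\|^2$. Thus (W) holds on $[-2,0)$ with $N'$ bubbles and $\delta\to0$. Lemma \ref{diss} gives
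\begin{equation}\label{loc}
\|w(0)\|^2+\int_{-1}^0\Omega^2\lesssim m^2 .
\end{equation}

\emph{Step 2: the linear limit.} Away from $x=0$ we have $u_n^p/m\to0$. We pass to a subsequence along which the following limits exist. By \eqref{static} and \eqref{loc}, $\|w\|_p^p/m\rightharpoonup\eta\ge0$ in $L^2(-1,0)$. Also $h/m\to h_\infty$ weakly$^*$, and $u_n(-1)/m$ tends vaguely to a measure $v_{-1}$. In view of \eqref{tails}, Duhamel's formula shows that for $-1<t\le0$, vaguely,
\[
u_n(t)/m\to v(t)=P_{t+1}v_{-1}+\int_{-1}^t\eta(\tau)k_{t-\tau}\,d\tau .
\]
By \eqref{loc}, $w(0)/m$ converges weakly in $L^{p+1}$. So $\av_{B_1}v(0)=1$. As $\alpha<b$, we also have $\int_{B_1}v(0)|x|^{-\alpha}<\infty$, which implies
\begin{equation}\label{dini}
\int_{-1}^0\eta(\tau)|\tau|^{-1}d\tau<\infty .
\end{equation}

Since $2a<b$, we have $Z_\theta\to G$ in $L^{(p+1)/p}_{\rm loc}$ as $\lambda+|z|\to0$. Hence, for fixed $n$, $\Phi(t)\to N'\la w(0),G\ra$ as $t\uparrow0$. Integrate \eqref{star} over $(t,0)$, divide by $m$, and use \eqref{Phi}, \eqref{loc} and Fatou's lemma. We get
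\begin{equation}\label{lim}
\la\chi v(0),G\ra\ge\la\chi v(t),G\ra+\int_t^0\la h_\infty,G\ra .
\end{equation}
The function $\chi v$ solves $(\partial_t+\Lambda)(\chi v)=\eta\,\delta_0+h_\infty$, where $\delta_0$ is the Dirac mass at $x=0$. Testing with $P_\eps G$ gives
\[
\la\chi v(0)-\chi v(t),P_\eps G\ra-\int_t^0\la h_\infty,P_\eps G\ra=\int_t^0\big(c_0\eps^{-\nu}\eta(\sigma)-\la v(\sigma),k_\eps\ra\big)d\sigma+O(\eps).
\]
We insert the formula for $v$, integrate in $\sigma$, and let $\eps\to0$. With $F(t)=\int_{-1}^t\eta(\tau)(t-\tau)^{-\nu}d\tau$, inequality \eqref{lim} becomes
\begin{equation}\label{F}
c_0F(0)\ge c_0F(t)+\int_t^0(P_{\sigma+1}v_{-1})(0)\,d\sigma .
\end{equation}
Here $F(0)<\infty$ by \eqref{dini}.

\emph{Step 3: the limit vanishes.} If $\nu=1$, then $\int_{-1}^0F<\infty$ forces $\eta=0$. If $\nu<1$, we use
\[
\int_0^\infty\big(1-(1-x)^{-\nu}1_{\{x<1\}}\big)x^{\nu-2}dx=0 .
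\]
This holds because the integrand is the derivative of $x^{\nu-1}((1-x)_+^{1-\nu}-1)/(1-\nu)$. Extend $F$ by $0$ to $t<-1$. Fubini's theorem applies by \eqref{dini}, and gives
\[
\int_{-\infty}^0(F(0)-F(t))|t|^{\nu-2}dt=0 .
\]
The integrand is non-negative by \eqref{F}. So $F(0)=0$, and again $\eta=0$. Now \eqref{F} shows that $v_{-1}=0$. Thus $v(0)=0$, which contradicts $\av_{B_1}v(0)=1$.
\end{proof}

\section{Behavior for large times}

We now know that $T=\infty$, and we complete the proof of Theorem \ref{dich}.

Suppose first that $N=0$. Lemma \ref{reg} b) at scale $t^{1/\alpha}/4$ gives $\|u(t)\|_\infty^{p-1}=o(1/t)$. The Feynman--Kac bound
\[
u(t)\le\exp\Big(\int_0^t\|u\|_\infty^{p-1}\Big)P_tu(0)
\]
then gives $\|u(t)\|_\infty\le t^{-d/\alpha+o(1)}$. So the exponent is bounded, and $u\le CP_tu(0)$.

From now on $N\ge1$. By Proposition \ref{res} and the monotonicity of the energy,
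\[
e(t):=E(u(t))-NE(U)\ge\int_t^\infty\omega^2 .
\]
Put $\ell=t^{1/\alpha}$, $\bar\mu=\max\mu_i$, and
\[
D(t)=\ell^{-1}\max_i(\lambda_i+|z_i|),\qquad M(t)=\|u(t)\|_1,\qquad m(t)=\ell^{-b}M(t).
\]
By \eqref{speed}, $D\to0$. The mass $M$ increases, and $M'=\|u\|_p^p=o(\ell^a+M^{1/p})$ by the H\"older bound in \eqref{mass}. Integration gives $m\le o(1)(1+m^{1/p})$, so $m\to0$.

For large $t$, the rescaled solution $w(\tau,y)=\ell^au(t\tau,\ell y)$ therefore satisfies (W) on $[\frac12,1)$, with $h=0$ and $m=m(t)$. Lemma \ref{diss} yields
\begin{equation}\label{em}
e(t)\lesssim m(t)^2,\qquad\int_t^{2t}\omega\lesssim\sqrt t\,m(t),\qquad\frac{tM'}M\lesssim1+\frac{\sqrt t\,\omega}m .
\end{equation}
Integrating the last bound we get $M(4t)\lesssim M(t)$. So (W) holds on $[\frac12,4)$, and $\int_1^4\Omega^2\lesssim m^2$. Now insert $\|\phi\|_{p+1}\lesssim\min(1,\Omega)$ in \eqref{mass} and integrate over $1\le\tau\le2$. For some $\eps_0>0$ we obtain
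\begin{equation}\label{rec}
M(2t)\le(1+Cm(t)^{\eps_0})M(t)+C\int_t^{2t}\bar\mu .
\end{equation}

Once $N=1$ is known, \eqref{conv} follows. Indeed, $e\to0$ gives convergence in $\dot H^s$. In the frame of $\theta(t)$, the solution tends to $U$ in $L^{p+1}$ uniformly on the preceding unit time interval. Lemma \ref{reg} makes it bounded and equicontinuous, so the convergence is uniform. In particular $\mu(t)\|u(t)\|_\infty$ then has a positive limit. It remains to prove that $N=1$ and to determine the behavior of the parameters.

\subsection{Convergence for $d>2\alpha$}

For large $k$ let $x_k=2^{k/2}m(2^k)$ and $S_k=1+\sum_{k_0\le j\le k}x_j$. By \eqref{speed} and \eqref{em}, $(\ell D)^s\lesssim S_k$ on $[2^k,2^{k+1}]$. Multiply \eqref{rec} by $(2t)^{-d/2\alpha}$, and note that $t^{1-d/2\alpha}\lambda^a=\lambda^s(\lambda/\ell)^{a-s}$ with $a>s$. This gives
\[
x_{k+1}\le\tfrac12x_k+C\eps_kS_k,\qquad\eps_k=\sup_{[2^k,2^{k+1}]}D^{a-s}\to0 .
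\]
Hence $x_k/S_k\to0$, and so $S_k=2^{o(k)}$. It follows that $\eps_k\lesssim(2^{-k/2}S_k)^{(a-s)/s}$ decays geometrically. Then so does $x_k/S_k$, and $S_k$ is bounded.

Thus $\int^\infty\omega<\infty$, and by \eqref{speed} all $\lambda_i$ and $z_i$ converge. The limits of the $\lambda_i$ are positive by Proposition \ref{high}. Since the mutual distances of the $\theta_i$ diverge, $N=1$. This finishes the case $d>2\alpha$.

\subsection{Growth for $d\le2\alpha$}

From here on $\Phi$ is formed with $u$ itself, so it is $\ell^{\alpha-a}$ times the corresponding quantity for $w$. Put $\bar M=\ell^{\alpha-a}m=t^{-\nu}M$. By \eqref{Phi} and \eqref{back}, for a fixed large $t_*$,
\begin{equation}\label{lower}
\Phi(t)\gtrsim t^{-\nu}\int_{B_\ell}u(t)\gtrsim t^{-\nu}\Big(1+\int_{t_*}^t\bar\mu\Big).
\end{equation}
By Lemma \ref{mono}, for $t\le t'<4t$,
\begin{equation}\label{almost}
\Phi(t')-\Phi(t)\ge-Cm(t)\bar M(t),\quad\text{and}\quad|\Phi(t')-\Phi(t)|\le Cm(t)\bar M(t)\ \text{ if }N=1 .
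\end{equation}

\emph{Step 1: $N=1$.} Let $c=\alpha/4b$. For $\sigma\le t$ we have $m(\sigma)\lesssim m(\sigma)^c\le m(t)^c(t/\sigma)^{1/4}$. So \eqref{speed} and \eqref{em} give $D^s\lesssim m^c$.

We work with the rescaled solution $w$. Choose $\tau\in[2,4)$ with $\Omega(\tau)\lesssim m$. At this time \eqref{static} gives
\[
\int wG_i\lesssim m+\|\phi\|_{p+1}+\sum_j\mu_j\log(1/\lambda_j)\lesssim m\log(1/m).
\]
By \eqref{Phi} and \eqref{star}, $\int_1^2\sum\cR_i\lesssim m\log(1/m)$. Suppose that $N\ge2$. Then $\sum\cR_i\gtrsim\bar\mu D^{-2a}$ by \eqref{inter}, and hence $\int_1^2\bar\mu=o(m)$.

In the original variables, \eqref{rec} now says that $M(2t)/M(t)\to1$. So $M=t^{o(1)}$. Therefore $\Phi(t\tau)\lesssim\bar M\log(1/m)\to0$. Summing \eqref{almost} over dyadic intervals, we find $\Phi(t)\le t^{-\nu-b/\alpha+o(1)}$. This contradicts \eqref{lower}.

\emph{Step 2: $\Phi$ has a limit $\Phi_\infty\in(0,\infty)$.} By \eqref{rec}, \eqref{lower} and \eqref{almost},
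\[
\bar M(2t)\le(2^{-\nu}+o(1))\bar M(t)+C\Phi(2t),\qquad\Phi(2t)\le\Phi(t)+o(\bar M(t)).
\]
So for each $\eps>0$, the quantity $\Phi+\eps\bar M$ eventually grows at most by the factor $1+C\eps$ when $t$ is doubled. Thus $\bar M\le t^{o(1)}$, and $m$ decays like a power of $t$. Iterating \eqref{rec} and using \eqref{lower}, we get
\begin{equation}\label{MPhi}
\bar M(t)\lesssim t^{-\nu}\Big(1+\int_{t_*}^t\mu\Big)\lesssim\Phi(t).
\end{equation}
Now \eqref{almost} reads $\Phi(t')=(1+O(m(t)))\Phi(t)$. The claim follows, and $\bar M$ is bounded.

\emph{Step 3: $\|\phi(t)\|\lesssim m(t)$ for all large $t$, where $\phi=u-U_\theta$.} Let $\mathcal B$ be the bilinear form of (F3). Fix $\Xi\in C_c^\infty$ on which it is negative for $\theta=(1,0)$. Rescale $\Xi$ like $U$, and put $y=\mathcal B(\phi,\Xi_\theta)$. We have $e=\frac12\mathcal B(\phi,\phi)+o(\|\phi\|^2)$. So (F3) and \eqref{orth} give $\|\phi\|^2\lesssim e+y^2$.

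By the equation, $y=\la R-u_t,\Xi_\theta\ra=O(\lambda^s\omega)+o(\|\phi\|)$. Hence $y^2\lesssim e+\lambda^\alpha\omega^2$. Also $|y'|\lesssim\lambda^{-s}\omega$ by \eqref{speed}. On $[t,t+\lambda(t)^\alpha]$ the scale is nearly constant, the oscillation of $y$ is $O(\sqrt{e(t)})$, and $\lambda^\alpha\omega^2\lesssim e(t)$ at some point. Thus $\|\phi(t)\|^2\lesssim e(t)\lesssim m(t)^2$.

\emph{Step 4: the rate for $d=2\alpha$.} Here $\nu=1$. By \eqref{Phi} and Step 3,
\[
\Phi_\infty+o(1)=\mu\int_{B_\ell}G_\theta^2+O(\bar M)=(c_1+o(1))\,\mu\log(\ell/\lambda)+O(\bar M)
\]
with $c_1>0$. Since $\bar M$ is bounded and $\ell/\lambda\to\infty$, we get $\mu\to0$. Then $\bar M\to0$ by \eqref{MPhi}, and also $\mu\log\lambda\to0$. Hence $\mu\log t\to\alpha\Phi_\infty/c_1$, which is the assertion.

\emph{Step 5: the rate for $d<2\alpha$.} Let $t_n\to\infty$ and $v_n(\tau,y)=t_nu(t_n\tau,t_n^{1/\alpha}y)$. Then $\|v_n(\tau)\|_1\lesssim\tau^\nu+o(1)$. By Step 3 and \eqref{mass}, locally uniformly in $\tau>0$,
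\[
v_n(\tau)=\mu_n(\tau)G_{\theta_n(\tau)}+\phi_n(\tau),\qquad\mu_n(\tau)=t_n^{1-\nu}\mu(t_n\tau),
\]
where $\mu_n$ and $\|\phi_n\|_{p+1}$ are bounded and $|\theta_n|\to0$. By \eqref{mass} again, the source $(\partial_\tau+\Lambda)v_n$ has bounded mass at such times and concentrates at $y=0$. So along a subsequence
\[
v_n(\tau)\to v(\tau)=\int_0^\tau\eta(\sigma)k_{\tau-\sigma}\,d\sigma
\]
vaguely, for some locally integrable $\eta\ge0$.

As $G\in L^2_{\rm loc}$, the functions $v_n(\tau)$ are bounded in $L^1\cap L^2_{\rm loc}$, and we may pass to the limit in \eqref{Phi}:
\[
\Phi_\infty=\la v(\tau),G\ra=c_0\int_0^\tau\eta(\sigma)(\tau-\sigma)^{-\nu}d\sigma\qquad(\tau>0).
\]
This is Abel's equation. Its only solution is $\eta=\eta_1\sigma^{\nu-1}$, with $\eta_1=\Phi_\infty\sin(\pi\nu)/(\pi c_0)$. Consequently $v(1,y)\sim\eta_1G(y)$ as $y\to0$.

If $\mu_\infty$ is a limit point of $\mu_n(1)$, then $v(1)-\mu_\infty G\in L^{p+1}$. Since $G\notin L^{p+1}_{\rm loc}$, this forces $\mu_\infty=\eta_1$. Therefore $\mu(t)\sim\eta_1t^{\nu-1}$. As $1-\nu=2-d/\alpha$, the proof of Theorem \ref{dich} is complete.\hfill$\Box$

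\subsection{Remarks and open questions}

For $d<2\alpha$, estimate \eqref{em} and the boundedness of $\bar M$ give $\int^\infty\omega<\infty$. So $z(t)$ converges, and the bubble concentrates at a single point. We have not examined the convergence of $z(t)$ when $d=2\alpha$.

Positivity is essential. Without it, and for $\alpha<2$, bubbles can concentrate in finite time if $2\alpha<d<3\alpha$ \cite{CWZ}, and towers of bubbles can persist as $t\to\infty$ if $d>3\alpha$ \cite{CWWY}.

Integrability of $\varphi$ enters mainly through the mass $M$, which controls the low frequencies. Fila and King also predict the rates for data decaying like $|x|^{-\gamma}$ with $(d-2)/2<\gamma\le d$. We expect Theorem \ref{main} to remain valid for $\gamma>\max(a,\alpha)$. For $\gamma\le\alpha$ the Riesz potential of $\varphi$ is infinite, and one would have to form $\Phi$ with $u-P_t\varphi$ in place of $u$. We leave these cases open.

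\begin{thebibliography}{99}\small
\bibitem{Ar} S. Aryan, Continuous in time bubbling and soliton resolution for non-negative solutions of the energy-critical nonlinear heat flow, preprint (2025).
\bibitem{BLW} M. Birkner, J. A. L\'opez-Mimbela, A. Wakolbinger, Comparison results and steady states for the Fujita equation with fractional Laplacian, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 22 (2005); arXiv:math/0302353.
\bibitem{Br} S. Brendle, Convergence of the Yamabe flow for arbitrary initial energy, J. Differential Geom. 69 (2005).
\bibitem{CWWY} L. Cai, J. Wang, J. Wei, W. Yang, Infinite time bubble towers in the fractional heat equation with critical exponent, arXiv:2209.10065.
\bibitem{CWZ} G. Chen, J. Wei, Y. Zhou, Finite time blow-up for the fractional critical heat equation in $\RR^n$, Nonlinear Anal. 193 (2020).
\bibitem{CFW} S. Chen, R. L. Frank, T. Weth, Remainder terms in the fractional Sobolev inequality, Indiana Univ. Math. J. 62 (2013).
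\bibitem{CLO} W. Chen, C. Li, B. Ou, Classification of solutions for an integral equation, Comm. Pure Appl. Math. 59 (2006).
\bibitem{CMR} C. Collot, F. Merle, P. Rapha\"el, Dynamics near the ground state for the energy critical nonlinear heat equation in large dimensions, Comm. Math. Phys. 352 (2017).
\bibitem{DdPS} J. D\'avila, M. del Pino, Y. Sire, Nondegeneracy of the bubble in the critical case for nonlocal equations, Proc. Amer. Math. Soc. 141 (2013).
\bibitem{dPMW} M. del Pino, M. Musso, J. Wei, Infinite-time blow-up for the 3-dimensional energy-critical heat equation, Anal. PDE 13 (2020).
\bibitem{DSWW} B. Deng, Y. Sire, J. Wei, K. Wu, Classification of blow-ups and monotonicity formula for half Laplacian nonlinear heat equation, arXiv:2002.01138.
\bibitem{FG} A. Figalli, F. Glaudo, On the sharp stability of critical points of the Sobolev inequality, Arch. Ration. Mech. Anal. 237 (2020).
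\bibitem{FK} M. Fila, J. R. King, Grow up and slow decay in the critical Sobolev case, Netw. Heterog. Media 7 (2012).
\bibitem{Fu} H. Fujita, On the blowing up of solutions of the Cauchy problem for $u_t=\Delta u+u^{1+\alpha}$, J. Fac. Sci. Univ. Tokyo 13 (1966).
\bibitem{GV} V. A. Galaktionov, J. L. V\'azquez, Continuation of blowup solutions of nonlinear heat equations in several space dimensions, Comm. Pure Appl. Math. 50 (1997).
\bibitem{Ge} P. G\'erard, Description du d\'efaut de compacit\'e de l'injection de Sobolev, ESAIM Control Optim. Calc. Var. 3 (1998).
\bibitem{KM} K. Kim, F. Merle, On classification of global dynamics for energy-critical equivariant harmonic map heat flow and radial nonlinear heat equation, Comm. Pure Appl. Math. 78 (2025).
\bibitem{Le} H. A. Levine, Some nonexistence and instability theorems for solutions of formally parabolic equations of the form $Pu_t=-Au+F(u)$, Arch. Ration. Mech. Anal. 51 (1973).
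\bibitem{Li} Y. Y. Li, Remark on some conformally invariant integral equations: the method of moving spheres, J. Eur. Math. Soc. 6 (2004).
\bibitem{Lieb} E. H. Lieb, Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities, Ann. of Math. 118 (1983).
\bibitem{QS} P. Quittner, Ph. Souplet, Superlinear Parabolic Problems, 2nd ed., Birkh\"auser, 2019.
\bibitem{QS2} P. Quittner, Ph. Souplet, Threshold, subthreshold and global unbounded solutions of superlinear heat equations, arXiv:2504.11813.
\bibitem{Sch} M. E. Schonbek, $L^2$ decay for weak solutions of the Navier--Stokes equations, Arch. Ration. Mech. Anal. 88 (1985).
\bibitem{Su} S. Sugitani, On nonexistence of global solutions for some nonlinear integral equations, Osaka J. Math. 12 (1975).
\bibitem{WW} K. Wang, J. Wei, Refined blowup analysis and nonexistence of Type II blowups for an energy critical nonlinear heat equation, preprint (2021).
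\bibitem{WZZ} J. Wei, Q. Zhang, Y. Zhou, On Fila--King conjecture in dimension four, J. Differential Equations 398 (2024).
\bibitem{We} F. B. Weissler, Existence and non-existence of global solutions for a semilinear heat equation, Israel J. Math. 38 (1981).
\end{thebibliography}

\end{document}
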